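# Discontinuity and Non-Convexity of the Channel Reliability Function

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the reliability function of a discrete memoryless channel can be discontinuous strictly between the zero-error capacity and the capacity. It can have arbitrarily many jumps, each by an arbitrarily large factor. The proof uses expander codes that meet Haemers' rank bound exactly, together with the dependence of that bound on the field. When the zero-error capacity is zero, we prove that the reliability function is continuous but need not be convex: after a change of scale, it can approximate any continuous non-increasing profile.

## I. Introduction

Let $W(y|x)$ be the transition probabilities of a discrete memoryless channel with finite alphabets $\mathcal X$ and $\mathcal Y$. A code of length $n$ is a list of $M$ words $\boldsymbol x_1,\dots,\boldsymbol x_M\in\mathcal X^n$, and the word $\boldsymbol x_m$ produces the output $\boldsymbol y$ with probability
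$$W^n(\boldsymbol y|\boldsymbol x_m)=\prod_{i=1}^n W(y_i|x_{m,i}).$$
Write $P_e(n,M)$ for the least average probability of error over all such codes and all decoders. With logarithms to base 2, the *reliability function* at rate $R>0$ is
$$E(R)\triangleq\limsup_{n\to\infty}-\frac1n\log P_e\big(n,\lceil 2^{nR}\rceil\big).\tag{1}$$
We denote the corresponding limit inferior by $\underline E(R)$. Our results hold for both.

Deleting the worst codeword does not increase the average probability of error, so $E$ and $\underline E$ are non-increasing. They are infinite below the zero-error capacity $C_0$ [1], and finite and positive between $C_0$ and the capacity $C$.

The work of Gallager [2] and of Shannon, Gallager and Berlekamp [3] determines $E(R)$ above the critical rate and, when $C_0=0$, in the limit $R\to0$. Bondaschi, Guillén i Fàbregas and Dalai [4] extended the zero-rate result to mismatched decoding for a broad class of channels and metrics. In the remaining range of rates, the random coding, expurgated, sphere-packing and straight-line bounds are all convex. To our knowledge, it has been open since [3] whether $E(R)$ itself must be convex, or even continuous, on $(C_0,C)$.

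The multi-letter expurgated bound was conjectured in [3] to be tight at low rates. Katsman, Tsfasman and Vlăduţ [5] disproved this with algebraic-geometry codes, and Dalai and Polyanskiy [6] gave an elementary counterexample. These results improve the lower bound and do not determine the shape of $E$. Boche and Deppe [7] studied a different question, the computability of $E$ as a function of the channel matrix. For the related trade-off between rate and minimum Hamming distance, continuity was proved by Manin [8].

In this paper we settle both questions.

1. **$E$ need not be continuous.** For every $J$ and $\Gamma$, there is a channel whose reliability function drops by a factor of at least $\Gamma$ at each of $J$ rates in $(C_0,C)$ (Theorem 2).
2. **$E$ is continuous when $C_0=0$.** More generally, it is continuous above an explicit threshold that depends only on the confusability graph (Theorem 1).
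3. **$E$ need not be convex, even if all transition probabilities are positive.** After rescaling the axes, it can approximate any continuous non-increasing profile away from rate zero (Theorem 3).

Section II proves the continuity result. Section III reduces the other two results to statements about minimum distance, for a general distance as in [9], and recalls the rank bound of Haemers [10]. Section IV constructs the jumps. It uses a Frankl–Wilson polynomial [11] on a union of orthogonal bases, a device employed in [12], [13] to separate the entanglement-assisted and unassisted zero-error capacities. We combine this device with the graph codes of Tanner [14] and of Sipser and Spielman [15]. Section V treats positive channels, using rank bounds over several fields as in Alon [16] and Alon and Lubetzky [17], and the distance amplification of [18].

## II. Zero-error capacity and continuity

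Two inputs $a,b$ are *confusable* if $W(y|a)W(y|b)>0$ for some $y$. A *clique* is a set of pairwise confusable inputs. Define
$$R^*\triangleq\min_{\nu}\max_{x\in\mathcal X}\ -\log\nu\{\mathcal K: x\in\mathcal K\},\tag{2}$$
where $\nu$ ranges over probability distributions on cliques. This is the logarithm of the fractional clique cover number, and $C_0\le R^*$ [1]. Let $W_{\min}$ be the least positive transition probability, and put
$$c\triangleq R^*+\log\frac1{W_{\min}}.$$

**Lemma 1.** *For all $M$ and $1\le k<n$,*
$$P_e\big(n-k,\lceil M2^{-kR^*}\rceil\big)\le 2^{kc}P_e(n,M).\tag{3}$$

*Proof.* Take an optimal code and decoder. Write $\boldsymbol x_m=(\boldsymbol u_m,\boldsymbol v_m)$ and $\boldsymbol y=(\boldsymbol y',\boldsymbol y'')$, where the second parts have length $k$.

Draw $k$ cliques independently from an optimal $\nu$. Each $\boldsymbol v_m$ lies in their Cartesian product with probability at least $2^{-kR^*}$. Hence there is a set $\mathcal M'$ of $M'=\lceil M2^{-kR^*}\rceil$ messages whose words $\boldsymbol v_m$ lie in one product of cliques.

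Fix $\boldsymbol y'$, and let $m^*$ maximize $W^{n-k}(\boldsymbol y'|\boldsymbol u_m)$ over $\mathcal M'$. To every other $m\in\mathcal M'$, assign an output $\boldsymbol y''$ that can be produced by both $\boldsymbol v_m$ and $\boldsymbol v_{m^*}$.

Let $\mathcal G\ne\varnothing$ be the set of messages assigned to a given $\boldsymbol y''$. At the output $(\boldsymbol y',\boldsymbol y'')$, the original decoder is wrong for all but at most one message of $\mathcal G\cup\{m^*\}$. By the choice of $m^*$, this output contributes at least
$$W_{\min}^k\sum_{m\in\mathcal G}W^{n-k}(\boldsymbol y'|\boldsymbol u_m)$$
to $MP_e(n,M)$. Summing over $\boldsymbol y''$ and $\boldsymbol y'$ gives
$$MP_e(n,M)\ge W_{\min}^k\sum_{\boldsymbol y'}\ \sum_{m\in\mathcal M',\,m\ne m^*(\boldsymbol y')}W^{n-k}(\boldsymbol y'|\boldsymbol u_m)\ge W_{\min}^kM'P_e(n-k,M').$$
Since $M/M'\le2^{kR^*}$, this proves (3). ∎

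**Theorem 1.** *For every channel and all $R^*<R<R'$,*
$$0\le E(R)-E(R')\le c\,\frac{R'-R}{R'-R^*}.\tag{4}$$
*The same holds for $\underline E$. In particular, both functions are locally Lipschitz on $(R^*,\infty)$.*

*Proof.* Put $t=(R'-R)/(R'-R^*)\in(0,1)$ and $k=\lceil tn\rceil$. Then $nR-kR^*\ge(n-k)R'$. For large $n$, Lemma 1 and monotonicity in $M$ give
$$P_e\big(n-k,\lceil2^{(n-k)R'}\rceil\big)\le2^{kc}P_e\big(n,\lceil2^{nR}\rceil\big).$$
Therefore $E(R)\le(1-t)E(R')+tc$. The same inequality holds for $\underline E$, because $n-k=\lfloor(1-t)n\rfloor$ takes every large integer value. All these exponents are finite, since $R>C_0$, and (4) follows. ∎

**Corollary 1.** *If $C_0=0$, then $E$ and $\underline E$ are continuous on $(0,\infty)$.*

*Proof.* In this case $\mathcal X$ is a clique, so $R^*=0$. ∎

A discontinuity above $C_0$ must therefore lie in $(C_0,R^*]$.

## III. Bounds on the probability of error

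A *distance* on a finite set $\mathcal X$ is a symmetric function $d:\mathcal X^2\to[0,\infty]$ with $d(x,x)=0$. Distinct symbols may be at distance zero, and no triangle inequality is required. The distance between two words is the sum of the distances between their symbols. Let
$$\delta_n(R)\triangleq\max\ \min_{m\ne m'}\frac1n\,d(\boldsymbol x_m,\boldsymbol x_{m'}),$$
where the maximum is over codes with $\lceil2^{nR}\rceil$ words. Let $\overline\delta(R)$ and $\underline\delta(R)$ be the upper and lower limits of $\delta_n(R)$.

Given $d$ and $T>0$, we define a channel $W_T$. Its output alphabet $\mathcal Y$ consists of the subsets of $\mathcal X$ of size one or two. With $K=\log(4|\mathcal Y|)$, $d_{\max}=\max_{a,b}d(a,b)$ and $2^{-\infty}=0$, set
$$W_T(y|a)\triangleq\begin{cases}2^{-K-Td(a,b)}&\text{if }y=\{a,b\},\ b\ne a,\\ 2^{-K-2Td_{\max}}&\text{if }a\notin y.\end{cases}\tag{5}$$
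The remaining probability, which is at least $3/4$, goes to $y=\{a\}$. The constant $K$ does not depend on $T$. If $d$ is finite, all transition probabilities are positive.

**Lemma 2.** *For the channel $W_T$ and every $R>0$,*
$$T\underline\delta(R)-R-K\le\underline E(R)\le E(R)\le T\overline\delta(R)+R+K.\tag{6}$$

*Proof.* For all $a,b$ we have
$$\sum_y\sqrt{W_T(y|a)W_T(y|b)}\le2^{1-Td(a,b)}.$$
This is clear for $a=b$. For $a\ne b$, the output $\{a,b\}$ contributes at most $2^{-Td(a,b)}$. By the Cauchy–Schwarz inequality, the outputs not containing $a$ contribute at most $\frac122^{-Td_{\max}}$, and so do those not containing $b$. The union and Bhattacharyya bounds now give, for $M=\lceil2^{nR}\rceil$,
$$P_e(n,M)\le M\,2^{n-Tn\delta_n(R)}.$$
This proves the first inequality, since $K\ge1$.

For the last inequality, note that
$$\sum_y\min\{W_T(y|a),W_T(y|b)\}\ge2^{-K-Td(a,b)}.$$
Every code with $M$ words has two words $\boldsymbol x,\boldsymbol x'$ at distance at most $n\delta_n(R)$. For any decoder, their probabilities of error add up to at least
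$$\sum_{\boldsymbol y}\min\{W_T^n(\boldsymbol y|\boldsymbol x),W_T^n(\boldsymbol y|\boldsymbol x')\}\ge2^{-nK-Tn\delta_n(R)}.$$
Dividing by $M$ completes the proof. ∎

Our upper bounds on $\overline\delta$ come from the following form of Haemers' bound.

**Definition 1.** Let $0\le\theta<\infty$. A *$\theta$-matrix* for $d$ over a field $\mathbb F$ is a matrix $G\in\mathbb F^{\mathcal X\times\mathcal X}$ such that $G(x,x)\ne0$ for all $x$, and $G(x,x')=0$ whenever $d(x,x')>\theta$.

**Lemma 3** (Haemers [10])**.** *If $d$ has a $\theta$-matrix of rank at most $r$, then every code with more than $r^n$ words has two words at distance at most $\theta n$. In particular, $\overline\delta(R)\le\theta$ for all $R>\log r$.*

*Proof.* Otherwise, every pair of codewords has a coordinate with $d>\theta$. The restriction of $G^{\otimes n}$ to the code is then diagonal and nonsingular, whereas $G^{\otimes n}$ has rank at most $r^n$. ∎

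## IV. Jumps of the reliability function

We first describe the idea. We construct a distance with values in $\{0,1,\infty\}$, and an integer $Q$, with three properties.

- Above the rate $\log Q$, a rank bound forces two codewords to be at distance zero.
- At the rate $\log Q$ exactly, there are codes whose minimum distance is linear in $n$.
- A rank bound over a different field shows that codes with infinite minimum distance have rate bounded away from $\log Q$.

The first two properties give a jump. The third places it strictly above the zero-error capacity.

The difficulty is the second property, because the usual ways of obtaining linear distance cost a positive rate. We avoid this cost by using no parity checks. The codewords are indexed by *all* labelings of the arcs of an expander. The local syndromes of a Tanner code appear only in the definition of $d$, where they help decide whether a nonzero distance equals $1$ or $\infty$.

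We begin with the set of labels.

**Lemma 4.** *Let $p\ge29$ be a prime and $\ell=4(p+1)$. There is a set $\mathcal A\subset\mathbb Z^\ell$ of vectors with $\langle a,a\rangle=p$ which is the disjoint union of $u\ge1$ orthogonal bases, and for which the matrix*
$$B(a,b)\triangleq1-\langle a,b\rangle^{p-1}\pmod p$$
*has the following properties.*

1. *$B(a,b)=1$ if $a=b$ or $\langle a,b\rangle=0$, and $B(a,b)=0$ otherwise.*
2. *$B$ has rank at most $u/2$ over $\mathbb F_p$.*

*Proof.* Consider the $N=2^{p-1}\binom\ell p$ lines spanned by the vectors of $\{0,\pm1\}^\ell$ with exactly $p$ nonzero entries. Signed permutations of the coordinates act transitively on these lines.

By Paley's construction [19], there is a square matrix $P$ of order $p+1$, with entries in $\{0,\pm1\}$, such that $PP^{\mathsf T}=pI$. The rows of $I_4\otimes P$ span $\ell$ mutually orthogonal lines of our family.

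Take a maximal collection of disjoint orthogonal $\ell$-tuples of these lines, and let $u$ be its size. A uniformly random signed permutation of one tuple meets their union in $u\ell^2/N$ lines on average. By maximality it always meets the union, so $u\ge N/\ell^2$. Form $\mathcal A$ by choosing one of the two vectors with entries in $\{0,\pm1\}$ on each line of the collection.

Distinct elements of $\mathcal A$ are not proportional, so $|\langle a,b\rangle|<p$. Property 1 follows from Fermat's little theorem.

Each column of $B$ is a polynomial in $a$ of degree at most $p$. Hence
$$\operatorname{rank}B\le\binom{\ell+p}{p}=\binom\ell p\prod_{i=0}^{p-1}\Big(1+\frac p{\ell-i}\Big)\le\binom\ell p\Big(\frac43\Big)^p\le32(p+1)^2\Big(\frac23\Big)^pu.$$
The coefficient of $u$ is less than $1/4$ at $p=29$ and decreases thereafter. ∎

Permutations $\pi_1,\dots,\pi_D$ of $[n]=\{1,\dots,n\}$ define a directed multigraph with $Dn$ arcs. The arc $(i,s)$ has tail $i$ and head $\pi_s(i)$. We need a standard expansion property.

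**Lemma 5.** *Let $D\ge2$ and $\gamma=1/(20D^2)$. For every $n$, the permutations can be chosen so that each nonempty $U\subset[n]$ with $|U|\le\gamma n$ contains both ends of fewer than $2|U|$ arcs.*

*Proof.* Choose the permutations independently and uniformly. If $|U|=j$, then any $2j$ given arcs with tails in $U$ have all their heads in $U$ with probability at most $(j/n)^{2j}$. The probability of failure is therefore at most
$$\sum_{1\le j\le\gamma n}\binom nj\binom{Dj}{2j}\Big(\frac jn\Big)^{2j}\le\sum_{1\le j\le\gamma n}\Big(\frac{e^3D^2j}{4n}\Big)^j\le\sum_{j\ge1}\Big(\frac{e^3}{80}\Big)^j<1.\qquad∎$$

The next lemma contains the main construction.

**Lemma 6.** *For every prime $p\ge29$ and every $\eta>0$, there are an integer $Q>2$, a number $\gamma\in(0,1)$, a set $\mathcal Z$ of size $Q^2$, and a distance $d:\mathcal Z^2\to\{0,1,\infty\}$ with the following properties.*

1. *Over every field of characteristic different from $p$, there is a $0$-matrix of rank at most $Q$.*
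2. *Over $\mathbb F_p$, there is a $1$-matrix of rank at most $\eta Q$.*
3. *For every $n$, there is a code in $\mathcal Z^n$ with exactly $Q^n$ words and minimum distance at least $\gamma n$.*

*Proof.* Take $\mathcal A$ from Lemma 4. For $a\in\mathcal A$, let $\beta(a)\in[u]$ be the index of its basis, and let $\iota(a)\in[\ell]$ be its position in that basis. Choose $D\ge2$ such that
$$(2Du\ell)^3\,2^{-D}\le\eta.\tag{7}$$
Put $\gamma=1/(20D^2)$, $Q=(u\ell)^D$ and $\mathcal Z=\mathcal A^{2D}$. We write a symbol of $\mathcal Z$ as
$$z=(a_1,\dots,a_D;\,b_1,\dots,b_D).$$

At most $(2Du\ell)^3$ symbols, including $z$ itself, differ from $z$ in at most three components. Greedy coloring thus gives a function $h$ on $\mathcal Z$, with at most $(2Du\ell)^3$ values, such that
$$z\ne z',\ \ h(z)=h(z')\quad\Longrightarrow\quad z\text{ and }z'\text{ differ in at least four components}.\tag{8}$$

Define an integer matrix $G$ and a matrix $H$ over $\mathbb F_p$ by
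$$G(z,z')\triangleq\prod_{s=1}^D\mathbf 1\{\beta(a_s)=\beta(a'_s)\}\,\langle b_s,b'_s\rangle,\tag{9}$$
$$H(z,z')\triangleq\mathbf 1\{h(z)=h(z')\}\prod_{s=1}^DB(a_s,a'_s)\,\mathbf 1\{\iota(b_s)=\iota(b'_s)\}.\tag{10}$$
Both are symmetric, with $G(z,z)=p^D$ and $H(z,z)=1$. Set
$$d(z,z')\triangleq\begin{cases}0&\text{if }G(z,z')\ne0,\\ 1&\text{if }G(z,z')=0\text{ and }H(z,z')\ne0,\\ \infty&\text{if }G(z,z')=0\text{ and }H(z,z')=0.\end{cases}\tag{11}$$

To prove property 1, regard $G$ as a matrix over the given field. Its diagonal entries remain nonzero, and it vanishes wherever $d>0$. It is a tensor product of $D$ matrices of rank $u$ and $D$ matrices of rank at most $\ell$. Its rank is thus at most $Q$.

To prove property 2, note that $H$ vanishes wherever $d>1$. Rank is submultiplicative under entrywise products, so Lemma 4 and (7) give
$$\operatorname{rank}H\le(2Du\ell)^3(u/2)^D\ell^D\le\eta Q.$$

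To prove property 3, take the graph of Lemma 5. To each of the $Q^n$ labelings $\lambda:[n]\times[D]\to\mathcal A$ of its arcs, associate the word with symbols
$$z_i=\Big(\lambda(i,1),\dots,\lambda(i,D);\ \lambda(\pi_1^{-1}(i),1),\dots,\lambda(\pi_D^{-1}(i),D)\Big).\tag{12}$$
The label of an arc appears as an $a$-component at its tail and as a $b$-component at its head.

Let $\boldsymbol z,\boldsymbol z'$ come from distinct labelings. Call an arc *changed* if its two labels $a,a'$ differ. There are three kinds of changed arcs.

1. *The labels are not orthogonal.* They lie in different bases, so $G=0$ at the tail. Also $B(a,a')=0$, so $H=0$ at the tail. Hence $d(\boldsymbol z,\boldsymbol z')=\infty$.
2. *The labels lie in the same basis.* They are orthogonal, so $G=0$ at the head. Also $\iota(a)\ne\iota(a')$, so $H=0$ at the head. Again $d(\boldsymbol z,\boldsymbol z')=\infty$.
3. *The labels are orthogonal and lie in different bases.* Then $G=0$ at both the tail and the head.

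Suppose that $d(\boldsymbol z,\boldsymbol z')<\infty$, so that all changed arcs are of the third kind. Let $U\ne\varnothing$ be the set of their endpoints. For $i\in U$ we have $G(z_i,z_i')=0$. Since the distance is finite, $d(z_i,z'_i)=1$ and $H(z_i,z'_i)\ne0$. In particular, $h(z_i)=h(z'_i)$.

By (8), the symbols $z_i$ and $z_i'$ differ in at least four components for every $i\in U$. Each changed arc accounts for exactly two differing components, so there are at least $2|U|$ changed arcs. All of them have both ends in $U$. Lemma 5 now gives
$$d(\boldsymbol z,\boldsymbol z')=|U|>\gamma n.\qquad∎$$

With $\eta<1$, Lemmas 2, 3 and 6 already give a channel with one jump above $C_0$. Using several primes gives several jumps. We write $E(R^+)$ for the limit of $E$ from the right.

**Theorem 2.** *For every integer $J\ge1$ and every $\Gamma>1$, there are a discrete memoryless channel and rates*
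$$C_0<R_1<\dots<R_J<C$$
*such that, for $j=1,\dots,J$,*
$$\infty>E(R_j)\ge\underline E(R_j)\ge\Gamma\,E(R_j^+)>0.\tag{13}$$
*In particular, both $E$ and $\underline E$ are discontinuous at every $R_j$.*

*Proof.* Take distinct primes $p_1,\dots,p_J\ge29$. Apply Lemma 6 to each, with $\eta=1/(J+1)$, to obtain $(\mathcal Z_k,d_k,Q_k,\gamma_k)$. Put $Q=Q_1\cdots Q_J$ and $\gamma=\min_k\gamma_k$, and define
$$R_j=\log\big((j+1)Q\big)\quad(0\le j\le J),\qquad\theta_j=\Big(\frac\gamma{2\Gamma}\Big)^j\quad(1\le j\le J),\qquad\theta_{J+1}=0.$$

The input alphabet $\mathcal X$ is the disjoint union of the sets
$$\mathcal X_j=\mathcal Z_1\times\dots\times\mathcal Z_j\times[N_j],\qquad N_j=(j+1)Q_{j+1}\cdots Q_J,\qquad1\le j\le J.$$
Two symbols of $\mathcal X_j$ are at distance $\infty$ if their last components differ. Otherwise they are at distance $\theta_j\max_{k\le j}d_k(z_k,z_k')$. Symbols in different sets $\mathcal X_j$ are at distance zero.

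We first bound the minimum distance from below. In $\mathcal X_j^n$, take the product of the first $j$ codes of Lemma 6 and of $[N_j]^n$. This code has exactly $2^{nR_j}$ words, and its minimum distance is at least $\gamma\theta_jn$. Thus
$$\underline\delta(R_j)\ge\gamma\theta_j,\qquad1\le j\le J.\tag{14}$$

Next we show that
$$\overline\delta(R)\le\theta_{k+1}\quad\text{for all }R>R_k,\qquad0\le k\le J.\tag{15}$$
Work over $\mathbb F=\mathbb F_{p_{k+1}}$ if $k<J$, and over $\mathbb F=\mathbb Q$ if $k=J$. On each $\mathcal X_j$ we form a tensor product of matrices, using the identity on $[N_j]$.

- If $j\le k$, use the $0$-matrices of $\mathcal Z_1,\dots,\mathcal Z_j$. The product is a $0$-matrix of rank at most $(j+1)Q\le(k+1)Q$.
- If $j>k$, use the $1$-matrix of $\mathcal Z_{k+1}$ and the $0$-matrices of the other factors. The product is a $\theta_j$-matrix, with $\theta_j\le\theta_{k+1}$. Its rank is at most $\eta(j+1)Q\le Q$.

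Each of these matrices can be written as $\langle v_x,w_{x'}\rangle$ with $v_x,w_{x'}\in\mathbb F^{(k+1)Q}$. Use the same expression when $x$ and $x'$ lie in different sets $\mathcal X_j$. Such pairs are at distance zero, so Definition 1 places no condition on them. We obtain a $\theta_{k+1}$-matrix on $\mathcal X$ of rank at most $(k+1)Q$, and Lemma 3 gives (15).

Now consider the channel $W_T$ of (5). By Lemma 2 and (15) with $k=0$, its reliability function is finite for $R>R_0$. Hence $C_0\le R_0<R_1$.

Since $d_{\max}=\infty$, every output can be produced by at most two inputs. A uniform input therefore gives
$$C\ge\log|\mathcal X|-1\ge\log\big((J+1)Q^2\big)-1>R_J.$$
In particular, $E(R_j^+)>0$ for all $j$.

Finally, (6), (14) and (15) give
$$\underline E(R_j)\ge T\gamma\theta_j-R_j-K,\qquad E(R_j^+)\le T\theta_{j+1}+R_j+K.$$
We have $\Gamma\theta_{j+1}\le\gamma\theta_j/2$, and neither $R_j$ nor $K$ depends on $T$. Thus (13) holds for all sufficiently large $T$. ∎

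**Corollary 2.** *For the channel of Theorem 2, let $F$ be a real function that is continuous at $R_1$. If $F\le E$ near $R_1$, then $F(R_1)\le\underline E(R_1)/\Gamma$. If $F\ge\underline E$ near $R_1$, then $F(R)\ge\frac\Gamma2E(R)$ on some interval to the right of $R_1$.*

*Proof.* In the first case, $F(R_1)\le E(R_1^+)$. In the second, $F(R_1)\ge\Gamma E(R_1^+)>0$, while $E(R)\le E(R_1^+)$ for $R>R_1$. Both claims follow from (13) and the continuity of $F$. ∎

So no bound that is continuous on $(C_0,C)$ is within a universal constant factor of the reliability function. This includes the expurgated bound optimized over all block lengths, which is a supremum of affine functions of $R$.

The construction also applies to the mismatched setting of [4]. There the decoder maximizes $\prod_iq(x_{m,i},y_i)$ for a fixed metric $q$ and breaks ties uniformly at random. Let $E^q$ be the corresponding reliability function.

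**Example 1.** Take $(\mathcal Z,d)$ from Lemma 6 with $\eta=1/2$. On input $z$, let the channel output $(z,\xi)$, where $\xi=1$ with probability $2^{-T}$ and $\xi=0$ otherwise. Let
$$q\big(z',(z,\xi)\big)=\mathbf 1\{d(z,z')\le\xi\}.$$
The transmitted word $\boldsymbol z$ always has metric $1$. Another word $\boldsymbol z'$ ties with it with probability $2^{-Td(\boldsymbol z,\boldsymbol z')}$. Lemmas 3 and 6 give
$$T\gamma-R\le E^q(R)\le T+R\qquad\text{for }\log Q-1<R\le\log Q.$$

On the other hand, consider any code with $M$ words. The words that have no partner at distance zero are pairwise at positive distance, so there are at most $Q^n$ of them. Each of the remaining words always ties with its partner. The probability of error is thus at least $\frac12(1-Q^n/M)$.

For large $T$, the mismatch capacity is therefore $\log Q$. At that rate, $E^q$ falls from an arbitrarily large finite value directly to zero.

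## V. Shape of the reliability function of positive channels

By Corollary 1, a channel with positive transition probabilities has a continuous reliability function. We now show that monotonicity is essentially the only restriction on its rescaled shape.

**Theorem 3.** *Let $f:[0,1]\to[0,1]$ be continuous and non-increasing, and let $0<\varepsilon<1$. There are a discrete memoryless channel with all transition probabilities positive, and numbers $L,T>0$, such that*
$$f(r)-\varepsilon\le\frac{\underline E(Lr)}T\le\frac{E(Lr)}T\le f(r)+\varepsilon\qquad\text{for all }r\in[\varepsilon,1].\tag{16}$$

*Proof.* Choose an integer $J\ge1/\varepsilon$ such that $f$ varies by at most $\varepsilon/4$ on every interval of length $2/J$. Put
$$f_j=f\big(\min\{j/J,1\}\big)\quad(1\le j\le J+1),\qquad\gamma=\frac1{8(J+1)},\qquad D=\Big\lceil\frac8{\gamma\varepsilon}\Big\rceil.$$

Let $\ell$ be a large perfect square. By Bertrand's postulate, there are distinct primes $p_1,\dots,p_{J+1}$ in $(\sqrt\ell,\,2^{J+1}\sqrt\ell\,]$. Let $\mathcal A=\{0,1\}^\ell$, with Hamming distance $d_{\rm H}$. For $a\ne b$, the number $d_{\rm H}(a,b)\le\ell$ is divisible by at most one of these primes.

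Call distinct $a,b$ *$j$-linked* if $d_{\rm H}(a,b)$ is divisible by one of $p_1,\dots,p_j$, and *$j$-separated* otherwise. Equal elements are neither.

An input symbol is a tuple
$$x=\big(a_j;\,b_{j,1},\dots,b_{j,D}\big)_{j=1}^{J+1}$$
of elements of $\mathcal A$. If $a_j,a_j'$ are $j$-separated for some $j$, set $d(x,x')=1/\gamma$. Otherwise set
$$d(x,x')=\max\big\{f_j:\ b_{j,s},b'_{j,s}\text{ are }j\text{-linked for some }s\big\},$$
where the maximum of the empty set is $0$. This distance is finite.

We first show that, for $1\le k\le J$,
$$\overline\delta(R)\le f_k\qquad\text{if }R>(k-\tfrac12)\ell.\tag{17}$$
Over $\mathbb F_{p_k}$, the matrix $B_k(a,b)=1-d_{\rm H}(a,b)^{p_k-1}$ is nonzero exactly when $p_k$ divides $d_{\rm H}(a,b)$. Since $d_{\rm H}(a,b)$ is affine in $a$, each column is a polynomial of degree less than $p_k$. Hence $B_k$ has rank at most $(\ell+1)^{p_k}$.

Take the tensor product of identity matrices on the components $a_j$ with $j<k$, and of copies of $B_k$ on all other components. At a nonzero entry, no pair $a_j,a_j'$ is $j$-separated. Moreover, no pair $b_{j,s},b'_{j,s}$ with $j<k$ is $j$-linked, because its Hamming distance is divisible by $p_k$. The product is therefore an $f_k$-matrix. Since $p_k=O(\sqrt\ell)$, its rank is at most
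$$2^{(k-1)\ell}(\ell+1)^{(J+1)(D+1)p_k}\le2^{(k-1/2)\ell}$$
for large $\ell$. Lemma 3 gives (17).

Next we show that, for $1\le k\le J$,
$$\underline\delta(R)\ge f_{k+1}-\varepsilon/4\qquad\text{if }R\le(k+\tfrac12)\ell.\tag{18}$$
A Hamming ball of radius $2\gamma n$ in $\mathcal A^n$ has at most $2^{n+2\gamma n\ell}$ elements. Greedy selection gives a code $\mathcal O\subset\mathcal A^n$ with at least $2^{n((1-2\gamma)\ell-1)}$ words, any two of which differ in at least $2\gamma n$ positions.

There are also maps $\sigma_1,\dots,\sigma_D:[n]\to[n]$ with the following property: whenever $|S|\ge\gamma n$, all but at most $\varepsilon n/4$ indices $i$ satisfy $\sigma_s(i)\in S$ for some $s$. Indeed, by a union bound over $S$ and the set of exceptional indices, random maps fail with probability at most $4^ne^{-\gamma D\varepsilon n/4}<1$.

Choose $\boldsymbol c_1,\dots,\boldsymbol c_{k+1}\in\mathcal O$ freely, and fix $\boldsymbol c_j$ for $j>k+1$. Let the $i$-th symbol of the codeword have components
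$$a_j=c_{j,i},\qquad b_{j,s}=c_{j,\sigma_s(i)}.$$
For $\ell\ge4(J+1)$, the rate of this code is at least $(k+1)((1-2\gamma)\ell-1)\ge(k+\frac12)\ell$.

Two distinct codewords have $\boldsymbol c_j\ne\boldsymbol c'_j$ for some $j\le k+1$. If these words are $j$-separated in at least $\gamma n$ positions, the codewords are at distance at least $n$. Otherwise they are $j$-linked on a set $S$ of at least $\gamma n$ positions. By the property of the maps $\sigma_s$, at least $(1-\varepsilon/4)n$ coordinates then contribute at least $f_j\ge f_{k+1}$ each. This proves (18).

Finally, put $L=J\ell$. For $r\in[\varepsilon,1]$, let $k$ be the integer with $k-\frac12<Jr\le k+\frac12$. Then $1\le k\le J$, and both $f_k$ and $f_{k+1}$ are within $\varepsilon/4$ of $f(r)$. By (17) and (18),
$$f(r)-\varepsilon/2\le\underline\delta(Lr)\le\overline\delta(Lr)\le f(r)+\varepsilon/4.$$
Since $d$ is finite, the channel $W_T$ has positive transition probabilities. Lemma 2 gives (16) for every $T\ge2(L+K)/\varepsilon$. ∎

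**Example 2.** Take $f(r)=1-r^2$ and $\varepsilon=0.01$. The resulting channel has $C_0=0$ and
$$E(0.6L)\ge0.63\,T>0.49\,T\ge\tfrac12\big(E(0.2L)+E(L)\big).$$
Thus $E$ is not convex. The same inequalities hold for $\underline E$.

**Remark.** The jumps of Theorem 2 are stable under perturbations that preserve the zeros of the channel. Multiplying each positive transition probability by a factor in $[1/2,2]$ changes $E$ and $\underline E$ by at most $1$, while the jumps grow linearly in $T$.

Moreover, the threshold $R^*$ in Theorem 1 cannot be replaced by $\alpha R^*+(1-\alpha)C_0$ for any fixed $\alpha<1$. In Lemma 6, the symbols with given values of $h$, of all $\beta(a_s)$ and of all $\iota(b_s)$ have $H=1$ pairwise, so they form a clique of $W_T$. Together with the bound on the rank of $H$, this gives
$$R^*\le\log Q+3\log(2Du\ell),\qquad C_0\le\log Q-D+3\log(2Du\ell).$$
For large $D$, the jump at $\log Q$ therefore lies above $\alpha R^*+(1-\alpha)C_0$.

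Our channels have very large alphabets, and the results do not decide whether the reliability function of the binary symmetric channel is convex. We also do not know whether a single channel can have infinitely many jumps.
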